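\documentclass[12pt, a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introquest}{Question}
\newtheorem{introconj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HC}{\mathbb{H}^2_{\mathbb{C}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Aspherical 4-manifolds on both sides of the BMY line]{Aspherical 4-manifolds on both sides of the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a constant $c>1/3$ such that every pair of integers $(\chi,\sigma)$ of equal parity with $|\sigma|\leq c\chi$ is realized by infinitely many closed oriented aspherical smooth 4-manifolds.
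For every $\delta<1/4$, we also construct a closed negatively $\delta$-pinched 4-manifold with $\chi<3\sigma$, so that the pinching constant in a theorem of Ville is optimal.
Finally, we determine which torus bundles have an $L^2$-acyclic aspherical filling.
It follows that Capovilla's construction of aspherical 4-manifolds with $\chi=\sigma>0$ is not valid. We do not recover those pairs.
\end{abstract}

\maketitle

\section{Introduction}

The geography problem for aspherical 4-manifolds asks which pairs of integers occur as the Euler characteristic $\chi$ and the signature $\sigma$ of a closed oriented example.
Poincar\'e duality forces $\chi\equiv\sigma \pmod 2$. The Singer conjecture on $L^2$-Betti numbers implies a second restriction, known as the Gromov--L\"uck inequality \cite[Chapter~11]{Lue02}.

\begin{introconj}\label{conj}
Every closed oriented aspherical 4-manifold satisfies $\chi\geq|\sigma|$.
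\end{introconj}

A proof of the Singer conjecture in dimension 4 has recently been announced \cite{OAI}. We do not rely on it.

On the side of constructions, Edmonds obtained the pairs $(13k+2n,k)$ with $k,n\geq0$. He also stated as a conjecture the real Bogomolov--Miyaoka--Yau inequality $\chi\geq3|\sigma|$ \cite[Section~9, Conjecture~4]{Edm20}.
Di Cerbo and Golla proved this inequality for geometrically decomposable aspherical manifolds, and found non-geometric examples with $\chi=3\sigma=12k$ \cite{DCG}.
We realize every admissible pair in a cone which is strictly larger than the cone $\chi\geq 3|\sigma|$.

\begin{introthm}\label{thm:geography}
There is a constant $c>1/3$ with the following property. For all integers $x,y$ with
\[
x\equiv y\pmod 2\qquad\text{and}\qquad |y|\leq cx,
\]
there are infinitely many homotopy types of closed oriented connected aspherical smooth 4-manifolds $X$ with $\chi(X)=x$ and $\sigma(X)=y$.
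\end{introthm}

The closest earlier work is that of Capovilla \cite{Cap}, whose main theorem asserts that the pairs $(n,n)$ are realized for all $n\geq1$.
The proof given there is not correct. A monodromy is miscalculated in \cite[Lemma~3.1]{Cap}, and no gluing of pieces of the kind used there can violate $\chi\geq3|\sigma|$. We prove this in Section~\ref{sec:fillings} (see Remark~\ref{rem:gap}).
As far as we know, Theorem~\ref{thm:geography} is therefore the first valid disproof of Edmonds's Conjecture~4.

Theorem~\ref{thm:geography} gives a full two-dimensional region of pairs, but it does not recover the statement claimed in \cite{Cap}.
We have not estimated our constant $c$, and we do not know whether $\chi=\sigma>0$ can occur. Granting the Singer conjecture, it cannot occur for a smooth manifold with residually finite fundamental group and a finite spin cover (Remark~\ref{rem:furuta}).

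Edmonds left open the Euler characteristics $1$, $5$, $7$ and $11$. We obtain the last three.

\begin{introcor}
Every non-negative integer other than $1$ is the Euler characteristic of a closed oriented connected aspherical smooth 4-manifold.
\end{introcor}
\begin{proof}
In Theorem~\ref{thm:geography}, take $y=0$ if $x$ is even, and $y=1$ if $x\geq3$ is odd.
\end{proof}

A Riemannian manifold is \emph{negatively $\delta$-pinched} if its sectional curvatures lie in $[-1,-\delta]$.
Ville proved that closed oriented negatively $1/4$-pinched 4-manifolds satisfy $\chi\geq3|\sigma|$ \cite{Vil85}, and Bettiol, Kummer and Mendes gave an upper bound for $|\sigma|/\chi$ for every $\delta$ \cite{BKM}.
Our construction shows that the real Bogomolov--Miyaoka--Yau inequality fails even in negative curvature, and that Ville's constant cannot be lowered.

\begin{introthm}\label{thm:pinched}
For every $0<\delta<1/4$, there is a closed oriented negatively $\delta$-pinched 4-manifold $X$ with $\chi(X)<3\sigma(X)$.
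\end{introthm}

Both theorems come from the following observation. Let $M$ be a closed complex hyperbolic surface, and let $\iota$ be an antiholomorphic involution with non-empty fixed surface $F$. Then $M/\iota$ is an oriented manifold, and
\[
3\sigma(M/\iota)-\chi(M/\iota)=-2\chi(F)>0.
\]
Such quotients have been studied for other purposes, for instance in \cite{SS, BSS}. The quotient metric has cone angle $\pi$ along $F$, so there is no general reason for $M/\iota$ to be aspherical. We show that the cone angle can be opened up to $2\pi$, keeping the curvature almost $1/4$-pinched, when $F$ has a wide tubular neighborhood.

The idea of changing a cone angle inside a wide tube is due to Gromov and Thurston \cite{GT87}. Minemyer \cite{Min23} carried it out, with almost $1/4$-pinching, for covers of complex hyperbolic manifolds branched along complex hypersurfaces. We borrow his device of slowly turning off the Heisenberg bracket.

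For Theorem~\ref{thm:geography}, we apply this construction to a surface with cusps. We then glue copies of the quotient to copies of a cusped complex hyperbolic surface with $\chi=1$, using torus bundles over surfaces as connecting pieces. This gluing scheme follows \cite{Edm20, DCG, Cap}.\\

An \emph{aspherical filling} of a closed oriented aspherical 3-manifold $Y$ is a compact oriented connected aspherical 4-manifold with $\pi_1$-injective boundary $Y$. The choice of connecting pieces is governed by the following question.

\begin{introquest}[\cite{Edm20}; see also {\cite[Question~1]{Cap}}]\label{quest}
Can an aspherical filling of $Y$ always be chosen with $\chi=0$?
\end{introquest}

We call a compact manifold \emph{$L^2$-acyclic} if all the $L^2$-Betti numbers of its universal cover vanish. This implies $\chi=0$. Let $T(\varphi)$ be the torus bundle over the circle with monodromy $\varphi\in\SL_2(\Z)$, and let $\SL_2(\Z)'$ be the derived subgroup.

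\begin{introthm}\label{thm:fillings}
The torus bundle $T(\varphi)$ has an $L^2$-acyclic aspherical filling if and only if $\varphi\in\pm\SL_2(\Z)'$.
If Conjecture~\ref{conj} holds, then this is also equivalent to the existence of an aspherical filling with $\chi=0$.
\end{introthm}

Since $\pm\SL_2(\Z)'$ has index 6, Conjecture~\ref{conj} implies a negative answer to Question~\ref{quest}.

Section~\ref{sec:blocks} sets up the gluing and describes the pieces taken from the literature. Section~\ref{sec:quotients} constructs the new piece and proves Theorems~\ref{thm:geography} and~\ref{thm:pinched}. Theorem~\ref{thm:fillings} is proved in Section~\ref{sec:fillings}. All manifolds are smooth.

\section{Gluing along circle bundles}
\label{sec:blocks}

In this section we reduce the construction of closed manifolds to a count involving two additive invariants.

For $e\in\Z$, let $D_e$ be the oriented disk bundle over the 2-torus whose zero section has self-intersection $e$. Then $\chi(D_e)=0$, $\sigma(D_e)=\sign(e)$ and $-D_e\cong D_{-e}$.

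A \emph{block} is a compact oriented connected aspherical 4-manifold $W$ such that each boundary component is $\pi_1$-injective and is diffeomorphic, preserving orientations, to $-\partial D_e$ for some $e$. We call $e$ the \emph{label} of the component. It is well defined: first homology determines $|e|$, and for $e\neq0$ the nilmanifold $\partial D_e$ has no orientation-reversing diffeomorphism.

If $W$ has labels $e_1,\dots,e_m$, we denote by $\widehat W$ the closed manifold $W\cup D_{e_1}\cup\dots\cup D_{e_m}$. We set $e(W)=\sum e_i$ and
\begin{equation}\label{eq:s}
s(W)=\sigma(\widehat W)-\frac{e(W)}3=\sigma(W)+\sum_{i=1}^m\Big(\sign(e_i)-\frac{e_i}3\Big)\in\tfrac13\Z .
\end{equation}
The second equality is Novikov additivity. If $W$ is closed, then $s(W)=\sigma(W)$.
Since $\sigma(\widehat W)$ has the parity of $\chi(\widehat W)=\chi(W)$, we have
\begin{equation}\label{eq:congruence}
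e(W)\equiv3\chi(W)-3s(W)\pmod 6 .
\end{equation}
Reversing the orientation changes the signs of $e$ and $s$.

Boundary components with opposite labels can be glued together. A connected manifold obtained from blocks in this way is a block, in which all the pieces are $\pi_1$-injective, by Whitehead's theorem \cite[Theorem~3.1]{Edm20}. The invariants $\chi$ and $s$ are additive under such gluings, the latter by \eqref{eq:s} and Novikov additivity.

We will use two standard facts from \cite[Theorems~1.35, 6.54 and~7.2]{Lue02}. A compact aspherical manifold whose fundamental group has an infinite amenable normal subgroup is $L^2$-acyclic. A union of $L^2$-acyclic manifolds along $\pi_1$-injective torus bundles is $L^2$-acyclic, by the Mayer--Vietoris sequence.

Let $B=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The abelianization of $\SL_2(\Z)$ is cyclic of order 12, the class of $B$ generates it, and $-\id$ has the same class as $B^6$.
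Translation in the first coordinate of the fiber makes $T(B^k)$ a circle bundle over a torus. We orient the fiber so that $T(B^k)=-\partial D_k$ for all $k$.

\begin{rem}\label{rem:bundles}
Suppose that $\varphi_1\cdots\varphi_m\in\SL_2(\Z)'$. For every large $g$, this element is a product of $g$ commutators. Hence there is an oriented torus bundle $U$ over a compact oriented surface of genus $g$ with $\partial U=T(\varphi_1)\sqcup\dots\sqcup T(\varphi_m)$. It is aspherical and $L^2$-acyclic, its boundary components are $\pi_1$-injective, and $b_1(U)\geq2g$.

A boundary component $T(-\id)$ can be capped off, as observed in \cite[proof of Corollary~3.5]{Cap}. The map $(z_1,z_2)\mapsto(z_1+\frac12,-z_2)$ of $\R^2/\Z^2$ commutes with $-\id$, so it defines a free orientation-reversing involution of $T(-\id)$. The mapping cylinder $J$ of the quotient map is an $L^2$-acyclic aspherical filling of $T(-\id)$. The map $H_2(\partial J;\Q)\to H_2(J;\Q)$ is onto by transfer, so $\sigma(J)=0$.
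\end{rem}

\begin{lemma}\label{lem:connector}
Let $e_1,\dots,e_m$ be integers whose sum is divisible by $6$. There are $L^2$-acyclic blocks $Z$ with labels $e_1,\dots,e_m$, with $\chi(Z)=s(Z)=0$, and with $b_1(Z)$ arbitrarily large.
\end{lemma}
\begin{proof}
If the sum is divisible by 12, let $Z=U$ be a bundle from Remark~\ref{rem:bundles} with boundary monodromies $B^{e_1},\dots,B^{e_m}$. Otherwise, add one boundary component with monodromy $-\id$ and let $Z=U\cup J$. In both cases $b_1(Z)\geq 2g-1$, and it only remains to compute $s(Z)$.

Meyer \cite[Section~5]{Mey73} constructed a class function $\mathcal M$ on $\SL_2(\Z)$, satisfying $\mathcal M(\varphi^{-1})=-\mathcal M(\varphi)$ and $\mathcal M(B^k)=\sign(k)-k/3$, with the following property. An oriented torus bundle over a compact oriented surface, with boundary monodromies $\varphi_i$, has signature $\nu\sum\mathcal M(\varphi_i)$. Here $\nu=\pm1$ depends only on the orientation conventions. Since $\mathcal M(-\id)=0=\sigma(J)$, we get
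\[
\sigma(Z)=\nu\sum_{i=1}^m\Big(\sign(e_i)-\frac{e_i}3\Big).
\]

To find $\nu$, consider the bundle $U_0$ over a pair of pants $P$ with monodromies $B,B,B^{-2}$. Meyer's formula gives $\sigma(U_0)=\nu$. On the other hand, $U_0$ is a circle bundle over $P\times S^1$, and $\widehat U_0$ is the boundary of the associated disk bundle. Thus $0=\sigma(\widehat U_0)=\nu+1+1-1$. So $\nu=-1$, and $s(Z)=0$ by \eqref{eq:s}.
\end{proof}

\begin{cor}\label{cor:closing}
Let $W_1,\dots,W_k$, with $k\geq1$, be blocks with non-empty boundary. Put $x=\sum\chi(W_i)$ and $y=\sum s(W_i)$. If $y$ is an integer and $x\equiv y\pmod2$, then there are closed oriented connected aspherical 4-manifolds $X$ with $\chi(X)=x$, $\sigma(X)=y$ and $b_1(X)$ arbitrarily large. If the $W_i$ are $L^2$-acyclic, then so is $X$.
\end{cor}
\begin{proof}
By \eqref{eq:congruence}, the sum of all the labels of the $W_i$ is divisible by 6. Let $Z$ be a block from Lemma~\ref{lem:connector} with the opposite labels, and let $X=Z\cup W_1\cup\dots\cup W_k$. Additivity gives $\chi(X)$ and $\sigma(X)$. The Mayer--Vietoris sequence gives $b_1(X)\geq b_1(Z)-b_1(\partial Z)$.
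\end{proof}

The next lemma restates the signature computation of \cite[Section~5]{DCG}. The use of surfaces with $\chi=1$ as building blocks is taken from \cite{Cap}.

\begin{lemma}\label{lem:ball}
Let $M$ be a non-compact complex hyperbolic surface of finite volume which has a smooth toroidal compactification by disjoint elliptic curves. The manifold $W$ obtained by truncating the cusps of $M$ is a block, and $s(W)=\chi(W)/3$.

In particular, there is a block $H$ with non-empty boundary, $\chi(H)=1$ and $s(H)=1/3$.
\end{lemma}
\begin{proof}
The manifold $W$ is aspherical and its boundary components are $\pi_1$-injective. It is the complement of a tubular neighborhood of the compactifying divisor $D$. So it is a block, the compactification is $\widehat W$, and $e(W)=D^2$.

Let $K$ be the canonical class of $\widehat W$. Hirzebruch--Mumford proportionality \cite{Mum77} states that $(K+D)^2=3\chi(W)$. By adjunction $K\cdot D=-D^2$, and hence
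\[
3\sigma(\widehat W)=K^2-2\chi(W)=(K+D)^2+D^2-2\chi(W)=\chi(W)+e(W).
\]
An example with $\chi=1$ was constructed by Hirzebruch \cite{Hir84}, and all such examples are classified in \cite[Theorem~1.1]{DCS18}.
\end{proof}

Copies of $H$ and $-H$ will account for the pairs with $|y|\leq x/3$. To go further, we need one block with non-empty boundary and $3s>\chi$.

\section{Smoothing real quotients}
\label{sec:quotients}

We normalize the complex hyperbolic plane $\HC$ to have sectional curvatures in $[-4,-1]$.
Let $M$ be a complete complex hyperbolic surface with an antiholomorphic isometric involution $\iota$, whose fixed set $F$ is compact and non-empty. Then $F$ is a totally geodesic Lagrangian surface of curvature $-1$, possibly disconnected or non-orientable. In particular $\chi(F)<0$.
We say that $F$ has \emph{width at least $R$} if the normal exponential map is an embedding on the vectors of length less than $R$.

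Let $S$ be the unit tangent bundle of $F$. We identify it with the unit normal bundle by $u\mapsto iu$. The involution $\iota$ preserves the orientation of $M$ and acts on $S$ by $u\mapsto -u$. Thus $M/\iota$ is an oriented smooth manifold, in which a neighborhood of $F$ is the disk bundle associated with the circle bundle $S/\pm$.

At $u\in S$, let $E_2$ be the horizontal lift of $u$, let $E_1$ be the horizontal lift of a unit vector orthogonal to $u$, and let $E_3$ be a unit vertical vector. Since $F$ has curvature $-1$, the signs can be chosen locally so that
\[
[E_2,E_3]=E_1,\qquad[E_3,E_1]=E_2,\qquad[E_1,E_2]=-E_3 .
\]
Let $\theta_1,\theta_2,\theta_3$ be the dual coframe. The squares $\theta_i^2$ are globally defined and descend to $S/\pm$. We consider metrics of the form
\begin{equation}\label{eq:metric}
dr^2+a_1(r)^2\theta_1^2+a_2(r)^2\theta_2^2+a_3(r)^2\theta_3^2 .
\end{equation}
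Along a unit speed geodesic $\gamma$ in $M$, the Jacobi operator has eigenvalue $-4$ on $i\gamma'$ and eigenvalue $-1$ on the orthogonal complement of $\gamma'$ and $i\gamma'$. Therefore, in normal polar coordinates about $F$, the metric of $M$ is \eqref{eq:metric} with
\begin{equation}\label{eq:CH}
(a_1,a_2,a_3)=(\cosh r,\cosh2r,\sinh r);
\end{equation}
compare \cite{Min18}.

In what follows, $(i,j,k)$ is always a cyclic permutation of $(1,2,3)$. We set
\[
h_i=\frac{a_i'}{a_i},\qquad
(\lambda_1,\lambda_2,\lambda_3)=\Big(\frac{a_1}{a_2a_3},\frac{a_2}{a_3a_1},-\frac{a_3}{a_1a_2}\Big),\qquad
\mu_i=\frac{\lambda_j+\lambda_k-\lambda_i}2 .
\]
In the orthonormal frame $v_0=\partial_r$, $v_i=E_i/a_i$, a tangent 2-plane is represented by a bivector $\sum_i(\xi_i\,v_0\wedge v_i+\zeta_i\,v_j\wedge v_k)$ with
\begin{equation}\label{eq:plucker}
\sum_i(\xi_i^2+\zeta_i^2)=1,\qquad\sum_i\xi_i\zeta_i=0 .
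\end{equation}

\begin{lemma}\label{lem:curvature}
The sectional curvature of this plane for the metric \eqref{eq:metric} is
\[
\kappa=\sum_i\big(P_i\xi_i^2+Q_i\zeta_i^2-2m_i\xi_i\zeta_i\big),
\]
where
\begin{gather*}
P_i=-h_i'-h_i^2,\qquad Q_i=\lambda_i\mu_i-\mu_j\mu_k-h_jh_k,\\
m_i=\mu_j(h_k-h_i)+\mu_k(h_j-h_i).
\end{gather*}
\end{lemma}
\begin{proof}
On a level set of $r$ we have $[v_j,v_k]=\lambda_iv_i$. As in \cite{Mil76}, the Koszul formula shows that its Levi-Civita connection is
\[
\bar\nabla_{v_i}v_i=0,\qquad\bar\nabla_{v_i}v_j=\mu_iv_k,\qquad\bar\nabla_{v_i}v_k=-\mu_iv_j .
\]
Hence $\bar R(v_j,v_k)v_k=(\lambda_i\mu_i-\mu_j\mu_k)v_j$, and the curvature operator of the level set is diagonal. The shape operator $\mathcal S=\nabla v_0$ is given by $\mathcal Sv_i=h_iv_i$. By the Gauss and Riccati equations, the curvature form of \eqref{eq:metric} is diagonal on the span of the $v_j\wedge v_k$, with entries $Q_i$, and on the span of the $v_0\wedge v_i$, with entries $P_i$. The mixed terms are given by the Codazzi equation:
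\[
R(v_j,v_k)v_0=(\bar\nabla_{v_j}\mathcal S)v_k-(\bar\nabla_{v_k}\mathcal S)v_j=m_iv_i .\qedhere
\]
\end{proof}

We regard $\kappa$ as a polynomial in $(\xi,\zeta)$ and in the nine numbers $(\lambda,h,h')$. The first case of the next lemma is the metric that we will use near $F$. The other two are limiting values of $(\lambda,h,h')$, which need not come from a metric of the form \eqref{eq:metric}.

\begin{lemma}\label{lem:models}
In each of the following cases, $-4\leq\kappa\leq-1$ for all $(\xi,\zeta)$ satisfying \eqref{eq:plucker}:
\begin{enumerate}
\item[(a)] $(a_1,a_2,a_3)=(\cosh2r,\cosh2r,2\sinh r)$, with $r>0$;
\item[(b)] $\lambda=0$, $h\in[1,2]^3$ and $h'=0$;
\item[(c)] $\lambda=(0,2w,0)$ with $0\leq w\leq1$, $h=(1,2,1)$ and $h'=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put
\[
A=\cosh2r,\qquad w=\frac{\sinh r}{A^2},\qquad b=\frac1{A^2}-w^2,\qquad m=\frac{(2-A)\cosh r}{A^3}.
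\]
Then $\mu=(-w,-w,w+1/a_3)$ and $h=(2\tanh 2r,2\tanh 2r,\coth r)$, so that $w(h_3-h_1)=m$. Lemma~\ref{lem:curvature} gives
\begin{gather*}
P=(-4,-4,-1),\qquad Q_1=Q_2=w^2-2-\frac2A,\qquad Q_3=3b-4,\\
(m_1,m_2,m_3)=(-m,-m,2m).
\end{gather*}
Using $2\sinh^2r=A-1$ and $2\cosh^2r=A+1$, we find
\[
A^6(b-m^2)=A^3(A-1)+2(A^2-1)\geq0 .
\]
Thus $m^2\leq b\leq1$. Since $A\geq1$, we also have $1+2/A-w^2\geq3b\geq3m^2$.

By \eqref{eq:plucker}, the mixed term of $\kappa$ is equal both to $-6m\xi_3\zeta_3$ and to $6m(\xi_1\zeta_1+\xi_2\zeta_2)$. Therefore
\begin{align*}
\kappa+4&=3\big(\xi_3^2-2m\xi_3\zeta_3+b\zeta_3^2\big)+\Big(2-\frac2A+w^2\Big)(\zeta_1^2+\zeta_2^2),\\
-1-\kappa&=\sum_{i=1,2}\Big(3\xi_i^2-6m\xi_i\zeta_i+\Big(1+\frac2A-w^2\Big)\zeta_i^2\Big)+3(1-b)\zeta_3^2 .
\end{align*}
Both expressions are non-negative by the inequalities above.

(b) Here $m_i=0$, while $P_i=-h_i^2$ and $Q_i=-h_jh_k$ lie in $[-4,-1]$.

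(c) Here $\mu=(w,-w,w)$, so that
\begin{gather*}
P=(-1,-4,-1),\qquad Q=(w^2-2,\,-1-3w^2,\,w^2-2),\\
(m_1,m_2,m_3)=(w,-2w,w).
\end{gather*}
Rewriting the mixed term as before, we obtain
\begin{align*}
\kappa+4&=3\sum_{i=1,3}(\xi_i-w\zeta_i)^2+(1-w^2)(2\zeta_1^2+3\zeta_2^2+2\zeta_3^2)\geq0,\\
-1-\kappa&=3(\xi_2-w\zeta_2)^2+(1-w^2)(\zeta_1^2+\zeta_3^2)\geq0 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:smoothing}
For every $\varepsilon>0$ there is $R>0$, independent of $(M,\iota)$, with the following property. If $F$ has width at least $R$, then $M/\iota$ has a complete smooth Riemannian metric with sectional curvatures in $[-4-\varepsilon,-1+\varepsilon]$, which agrees with the quotient metric outside the $R$-neighborhood of $F$.
\end{lemma}
\begin{proof}
We join the metric of case (a) to a translate of \eqref{eq:CH}, staying close to cases (b) and (c) on the way. We work with $\ell=(\log a_1,\log a_2,\log a_3)$, so that $h=\ell'$ and $\log|\lambda_i|=\ell_i-\ell_j-\ell_k$.

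The values of $(\lambda,h,h')$ in cases (b) and (c) form a compact set. We can therefore fix $\eta\in(0,1)$ such that $\kappa\in[-4-\varepsilon,-1+\varepsilon]$ whenever $(\lambda,h,h')$ is within $3\eta$ of this set in the maximum norm. Let $L\geq4/\eta$ be a large number. Below, $o(1)$ denotes a quantity that tends to zero as $L\to\infty$, uniformly in $r$. Put
\begin{align*}
\ell^{\rm in}(r)&=\big(\log\cosh2r,\ \log\cosh2r,\ \log(2\sinh r)\big),\\
\ell^{\rm out}(r)&=\big(\log\cosh(r+L),\ \log\cosh(2r+2L),\ \log\sinh(r+L)\big).
\end{align*}

We first join the asymptotes of these two functions. Let $r_1=2L-\log2$ and $r_2=r_1+2L/\eta$. Let $p\colon\R\to\R^3$ be the continuous piecewise affine map with $p(r)=(2r-\log2,\,2r-\log2,\,r)$ for $r\leq L$, and with
\[
p'=\begin{cases}
(1,2,2)&\text{on }(L,r_1),\\
(1,2+\eta,1)&\text{on }(r_1,r_2),\\
(1,2,1)&\text{on }(r_2,\infty).
\end{cases}
\]
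For $r\geq r_2$ we get $p(r)=(r+L-\log2,\,2r+2L-\log2,\,r+L-\log2)$, which is the asymptote of $\ell^{\rm out}$. For $r\geq1$ we have $r\leq p_3\leq p_1\leq p_2$, and hence
\begin{equation}\label{eq:small}
p_1-p_2-p_3\leq-r,\qquad p_3-p_1-p_2\leq-r .
\end{equation}
The remaining combination is
\begin{equation}\label{eq:bracket}
p_2-p_3-p_1=\begin{cases}
-r&\text{for }r\leq r_1,\\
-r_1+\eta(r-r_1)&\text{for }r_1\leq r\leq r_2,\\
\log2&\text{for }r\geq r_2 .
\end{cases}
\end{equation}

Next we smooth $p$. Let $q$ be its convolution with an even smooth function of integral 1, supported in $[-1/\eta,1/\eta]$ and with values in $[0,\eta]$. Then $q=p$ outside $[L-1/\eta,r_2+1/\eta]$, and $q'\in[1,2+\eta]^3$. Each $p_i'$ has total variation at most 2, so $|q_i''|\leq2\eta$.

Let $r_3=r_2+1/\eta+1$. Define $\ell$ to be $\ell^{\rm in}$ on $(0,L/2]$, $q$ on $[L/2+1,r_3-1]$, and $\ell^{\rm out}$ on $[r_3,\infty)$. On the two remaining intervals, which have length 1, interpolate with a fixed cut-off function. The $C^2$-norm of $\ell-q$ on $[L/2,\infty)$ is then $o(1)$.

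We now check the curvature. For $r\leq L/2$ we are in case (a). For $r\geq L/2$, formulas \eqref{eq:small} and \eqref{eq:bracket} and the bound on $q''$ give
\[
\lambda_1=o(1),\qquad\lambda_3=o(1),\qquad0<\lambda_2\leq2+o(1),\qquad|h_i'|\leq2\eta+o(1).
\]
If $L/2\leq r\leq r_1+1/\eta$, then \eqref{eq:bracket} also gives $\lambda_2=o(1)$, so $(\lambda,h,h')$ is within $2\eta+o(1)$ of case (b). If $r\geq r_1+1/\eta$, then $q'$ is within $\eta$ of $(1,2,1)$, so $(\lambda,h,h')$ is within $2\eta+o(1)$ of case (c). We fix $L$ so large that these distances are at most $3\eta$. The curvature bounds then hold for all $r>0$.

Finally, set $R=r_3+L+1$. The $R$-neighborhood of $F$ in $M/\iota$, with $F$ removed, is $(0,R)\times S/\pm$. We transport our metric to it by a diffeomorphism $(0,r_3+1)\to(0,R)$ which is the identity near 0 and is $r\mapsto r+L$ for $r\geq r_3$. By \eqref{eq:CH}, the result agrees with the quotient metric near the outer end. Near $F$ it is
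\[
dr^2+\sinh^2(r)\,(2\theta_3)^2+\cosh^2(2r)\,g_F ,
\]
where $g_F=\theta_1^2+\theta_2^2$ is the metric of $F$. Locally over $F$, the form $2\theta_3$ is a connection form on $S/\pm$ with integral $2\pi$ on each fiber. So the metric extends smoothly across $F$. It is complete because we have changed the quotient metric only on a compact set.
\end{proof}

Involutions whose fixed surface is wide can be found on congruence covers.

\begin{lemma}\label{lem:arithmetic}
For every $R>0$, there are pairs $(M,\iota)$ of each of the following types such that $F$ is non-empty, compact and of width at least $R$:
\begin{enumerate}
\item[(i)] $M$ is closed;
\item[(ii)] $M$ is as in Lemma~\ref{lem:ball}, and $\iota$ maps no cusp to itself.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the Hermitian form $\Phi=|z_1|^2+|z_2|^2-\alpha|z_3|^2$ over a ring $\mathcal O$. In case (i) we take $\alpha=\sqrt2$ and $\mathcal O=\Z[\sqrt2,i]$. In case (ii) we take $\alpha=3$ and $\mathcal O=\Z[i]$. For $N=3^k$ with $k\geq2$, let $\Gamma_N$ be the group of matrices in $\GL_3(\mathcal O)$ which preserve $\Phi$ and are congruent to the identity modulo $N$.

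These groups are arithmetic lattices in $\mathrm U(2,1)$. They are cocompact in case (i), because the Galois conjugate of $\Phi$ is definite. They are not cocompact in case (ii), because $(1,1+i,1)$ is isotropic. Principal congruence subgroups of level at least 3 are neat. Hence $\Gamma_N$ acts freely on $\HC$, and in case (ii) the surface $M=\HC/\Gamma_N$ has a smooth toroidal compactification by disjoint elliptic curves \cite{AMRT, Mum77}.
Coordinatewise complex conjugation $\rho$ normalizes $\Gamma_N$. It induces an involution $\iota$ of $M$, whose fixed set $F$ contains the image of $[0:0:1]$.

We show that in case (ii) no cusp is preserved. Otherwise, there are a primitive isotropic vector $z\in\Z[i]^3$ and $\gamma\in\Gamma_N$ such that $\gamma\bar z$ is a multiple of $z$. The factor is a unit, since both vectors are primitive. Thus $\bar z$ is a multiple of $z$ modulo 9. As 3 is prime in $\Z[i]$, some coordinate of $z$ is invertible modulo 9. Dividing by it, we obtain a vector over $\Z[i]/9$ which has a coordinate equal to 1, and so is equal to its conjugate. This vector is a solution of
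\[
n_1^2+n_2^2\equiv3n_3^2\pmod9
\]
in integers which are not all divisible by 3. But reduction modulo 3 shows that 3 divides $n_1$ and $n_2$, and then 3 divides $n_3$, a contradiction. It follows that $F$ misses a neighborhood of every cusp, so $F$ is compact.

It remains to estimate the width. The preimage of $F$ in $\HC$ is the disjoint union of the real planes fixed by the involutions in the coset $\Gamma_N\rho$. Since $F$ is compact, the least distance $d>0$ between two of these planes is attained. The normal exponential map of each plane is a diffeomorphism onto $\HC$, so $F$ has width at least $d/2$.

Take two planes at distance $d$. The two corresponding involutions reverse the common perpendicular geodesic. Their product $\gamma\in\Gamma_N$ therefore translates it by $2d$.

In case (i), the $\Gamma_N$ are nested normal subgroups of the cocompact lattice $\Gamma_9$, and their intersection is trivial. So their least translation lengths tend to infinity, and $d\to\infty$.

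In case (ii), the eigenvalues of $\gamma$ have absolute values $e^{2d},1,e^{-2d}$. So the coefficients of its characteristic polynomial have absolute value at most $2\cosh2d+1$. This polynomial lies in $\Z[i][t]$, is congruent to $(t-1)^3$ modulo $N$, and is different from $(t-1)^3$. Hence $2\cosh2d+1\geq N-3$, and again $d\to\infty$.
\end{proof}

\begin{cor}\label{cor:block}
Let $0<\varepsilon<1$, let $R$ be given by Lemma~\ref{lem:smoothing}, and let $(M,\iota)$ be given by Lemma~\ref{lem:arithmetic}. Let $W$ be obtained from $M$ by removing small $\iota$-invariant horoball neighborhoods of the set of cusps, if there are any. Then $V=W/\iota$ is a block, and
\[
\chi(V)=\frac{\chi(W)+\chi(F)}2,\qquad3s(V)-\chi(V)=-2\chi(F)>0 .
\]
\end{cor}
\begin{proof}
By Lemma~\ref{lem:smoothing} and the Cartan--Hadamard theorem, $M/\iota$ is aspherical. So is its deformation retract $V$. We choose the cusp neighborhoods disjoint from each other and from the $R$-neighborhood of $F$. Since $\iota$ exchanges them in pairs, each end of $M/\iota$ is isometric to one of them. Such an end is locally convex, and hence $\pi_1$-injective \cite[Proposition~II.4.14]{BH99}. Thus $V$ is a block, and $e(W)=2e(V)$.

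Extend $\iota$ to $\widehat W$ by exchanging the disk bundles in pairs. The quotient is $\widehat V$ and the fixed set is still $F$. The formula for $\chi(V)$ follows by counting cells. The $G$-signature theorem for involutions \cite[Proposition~6.15]{AS68} gives
\[
2\sigma(\widehat V)=\sigma(\widehat W)+F\cdot F,
\]
where $F\cdot F$ is the normal Euler number, which is defined even if $F$ is non-orientable.

Multiplication by $i$ identifies the tangent and normal bundles of $F$. If $(u_1,u_2)$ is a tangent frame of $F$, then $(u_1,u_2,iu_1,iu_2)$ is negatively oriented. Hence $F\cdot F=-\chi(F)$, and so $2s(V)=s(W)-\chi(F)$.
Moreover $3s(W)=\chi(W)$, by Hirzebruch proportionality in case (i) and by Lemma~\ref{lem:ball} in case (ii). Therefore
\[
3s(V)-\chi(V)=\frac{\chi(W)-3\chi(F)}2-\frac{\chi(W)+\chi(F)}2=-2\chi(F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geography}]
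Fix a block $V$ from Corollary~\ref{cor:block}, with $\varepsilon=1/2$ and $M$ of type (ii). Its boundary is non-empty. Consider the positive integers
\[
f=-\chi(F),\qquad n=\chi(V)+f=\frac{\chi(W)+f}2,
\]
and set
\[
c=\frac13+\frac2{3n}.
\]

Let $x\equiv y\pmod2$ and $|y|\leq cx$. If $x=0$, then $y=0$, and we take the products of a 2-torus with the closed oriented surfaces of positive genus. So assume $x>0$. By reversing orientations, we may also assume $y\geq0$.

Let $t=(3y-x)/2$, which is an integer. The additive invariant $(3s-\chi)/2$ takes the values $0$, $-1$ and $f$ on the blocks $H$, $-H$ and $V$, respectively.

If $t\leq0$, we take $-t$ copies of $-H$ and $x+t=(x+3y)/2$ copies of $H$.

If $t>0$, then the inequality $y\leq cx$ says that $tn\leq x$. We take $t$ copies of $V$, $t(f-1)$ copies of $-H$, and $x-t(n-1)$ copies of $H$.

In both cases the Euler characteristics add up to $x$, and the values of $(3s-\chi)/2$ add up to $t$. So the values of $s$ add up to $y$. Corollary~\ref{cor:closing} now gives closed oriented connected aspherical manifolds with $\chi=x$, $\sigma=y$ and unbounded first Betti number.
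\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pinched}]
Choose $0<\varepsilon<1$ with $(1-\varepsilon)/(4+\varepsilon)\geq\delta$. Let $X=M/\iota$ be the block of Corollary~\ref{cor:block}, with $M$ of type (i). It is closed, so $3\sigma(X)=3s(X)>\chi(X)$. The metric of Lemma~\ref{lem:smoothing}, multiplied by $4+\varepsilon$, is negatively $\delta$-pinched.
\end{proof}

\section{Obstructing small fillings}
\label{sec:fillings}

In this section we show that the divisibility condition in Lemma~\ref{lem:connector} is necessary. We then deduce Theorem~\ref{thm:fillings} and discuss the line $\chi=\sigma$.

\begin{lemma}\label{lem:obstruction}
Let $W$ be a block with $\chi(W)=0$. Suppose that $W$ is $L^2$-acyclic, or that Conjecture~\ref{conj} holds. Then $s(W)=0$ and $e(W)\equiv0\pmod6$.
\end{lemma}
\begin{proof}
If $W$ is closed, let $X=W$. Otherwise, $6s(W)$ is an even integer, so we can apply Corollary~\ref{cor:closing} to six copies of $W$. This gives a closed aspherical manifold $X$ with $\chi(X)=0$ and $\sigma(X)=6s(W)$.

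If Conjecture~\ref{conj} holds, then $\sigma(X)=0$. If $W$ is $L^2$-acyclic, then so is $X$, and Atiyah's $L^2$-index theorem \cite{Ati76} gives $|\sigma(X)|\leq b_2^{(2)}(X)=0$. In either case $s(W)=0$, and the congruence follows from \eqref{eq:congruence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fillings}]
If $\varphi\in\pm\SL_2(\Z)'$, then Remark~\ref{rem:bundles} gives an $L^2$-acyclic aspherical filling of $T(\varphi)$, of the form $U$ or $U\cup J$.

Conversely, suppose that $T(\varphi)$ has an aspherical filling with $\chi=0$. Choose $k$ such that $\varphi$ and $B^k$ have the same class in the abelianization. Attach to the filling a bundle from Remark~\ref{rem:bundles} with boundary $T(\varphi^{-1})\sqcup T(B^k)$. The result is a block $W$ with $\chi(W)=0$ and $e(W)=k$, and it is $L^2$-acyclic if the filling is. Under either hypothesis of the theorem, Lemma~\ref{lem:obstruction} shows that 6 divides $k$. This means that $\varphi\in\pm\SL_2(\Z)'$.
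\end{proof}

\begin{rem}\label{rem:gap}
The manifold with $\chi=\sigma=n$ proposed in \cite[Theorem~1]{Cap} is assembled from $n$ complex hyperbolic blocks with $\chi=1$ and two $L^2$-acyclic blocks \cite[Remark~3.3]{Cap}. By Lemmas~\ref{lem:ball} and~\ref{lem:obstruction}, every closed manifold assembled in this way has $|\sigma|\leq n/3$. For $n=1$, one of the pieces would be an $L^2$-acyclic aspherical filling of $T(B^4)$, and Theorem~\ref{thm:fillings} shows that there is none. Neither conclusion depends on Conjecture~\ref{conj}.

The error lies in the proof of \cite[Lemma~3.1]{Cap}, whose notation we use here. The semi-bundle $N(\varphi)$ contains two Klein bottle neighborhoods $R$ and $R'$, and crossing from $R$ to $R'$ acts on the torus by $\varphi$. Two thickened copies of $N(\varphi)$ are glued by attaching $R$ in each copy to $R'$ in the other, through a map which acts on the torus by $\tau=\operatorname{diag}(-1,1)$. A loop around the resulting torus bundle crosses from $R$ to $R'$ twice in the same direction. So its monodromy is $(\tau\varphi)^2$, up to conjugacy and inversion, rather than $\varphi\tau\varphi^{-1}\tau$. For $\varphi=B^k$ this is the identity, rather than $B^{2k}$.

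The virtual filling result \cite[Theorem~3]{Cap} does not depend on that lemma and is not affected.
\end{rem}

\begin{rem}\label{rem:furuta}
There is a known obstruction to approaching the line $\chi=|\sigma|$; see \cite[Section~1]{Kat}. By the theorems of Donaldson and Furuta \cite{Fur01}, closed smooth spin 4-manifolds satisfy $b_2\geq\frac54|\sigma|$. Suppose that a closed oriented 4-manifold $X$ has residually finite fundamental group and a finite spin cover. Applying this inequality to a tower of covers, together with L\"uck's approximation theorem \cite[Chapter~13]{Lue02}, gives $b_2^{(2)}(X)\geq\frac54|\sigma(X)|$. If $X$ is aspherical and satisfies the Singer conjecture, then $|\sigma(X)|\leq\frac45\chi(X)$.

We do not know the supremum of $|\sigma|/\chi$ over closed oriented aspherical 4-manifolds with $\chi>0$. Theorem~\ref{thm:geography} shows that it is greater than $1/3$.
\end{rem}

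\begin{thebibliography}{AMRT}

\bibitem[AMRT]{AMRT} A.~Ash, D.~Mumford, M.~Rapoport and Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Ati76]{Ati76} M.~F.~Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), 43--72.

\bibitem[AS68]{AS68} M.~F.~Atiyah and I.~M.~Singer, \emph{The index of elliptic operators: III}, Ann. of Math. 87 (1968), 546--604.

\bibitem[BSS]{BSS} R.~\.I.~Baykur, A.~I.~Stipsicz and Z.~Szab\'o, \emph{Small Lefschetz fibrations on the BMY line}, arXiv:2610.02261.

\bibitem[BKM]{BKM} R.~G.~Bettiol, M.~Kummer and R.~A.~E.~Mendes, \emph{Geography of pinched four-manifolds}, arXiv:2106.02138.

\bibitem[BH99]{BH99} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cap]{Cap} P.~Capovilla, \emph{Aspherical 4-manifolds with positive Euler characteristic and their geography}, arXiv:2511.15577.

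\bibitem[DCG]{DCG} L.~F.~Di Cerbo and M.~Golla, \emph{The signature of geometrically decomposable aspherical 4-manifolds}, arXiv:2306.15501.

\bibitem[DCS18]{DCS18} L.~F.~Di Cerbo and M.~Stover, \emph{Classification and arithmeticity of toroidal compactifications with $3\bar c_2=\bar c_1^2=3$}, Geom. Topol. 22 (2018), 2465--2510.

\bibitem[Edm20]{Edm20} A.~L.~Edmonds, \emph{Aspherical 4-manifolds of odd Euler characteristic}, Proc. Amer. Math. Soc. 148 (2020), 421--434.

\bibitem[Fur01]{Fur01} M.~Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture}, Math. Res. Lett. 8 (2001), 279--291.

\bibitem[GT87]{GT87} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987), 1--12.

\bibitem[Hir84]{Hir84} F.~Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. 266 (1984), 351--356.

\bibitem[Kat]{Kat} T.~Kato, \emph{Covering monopole map and higher degree in non commutative geometry}, arXiv:1606.02402.

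\bibitem[L\"uc02]{Lue02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Mey73]{Mey73} W.~Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973), 239--264.

\bibitem[Mil76]{Mil76} J.~Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. 21 (1976), 293--329.

\bibitem[Min18]{Min18} B.~Minemyer, \emph{Real hyperbolic hyperplane complements in the complex hyperbolic plane}, Adv. Math. 338 (2018), 1038--1076.

\bibitem[Min23]{Min23} B.~Minemyer, \emph{K\"ahler manifolds with an almost $1/4$-pinched metric}, arXiv:2307.15550.

\bibitem[Mum77]{Mum77} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977), 239--272.

\bibitem[OAI]{OAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint, September 2026, github.com/openai/math.

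\bibitem[SS]{SS} A.~I.~Stipsicz and Z.~Szab\'o, \emph{The real quotient of the Cartwright--Steger surface}, arXiv:2609.09207.

\bibitem[Vil85]{Vil85} M.~Ville, \emph{On $\frac14$-pinched 4-dimensional Riemannian manifolds of negative curvature}, Ann. Global Anal. Geom. 3 (1985), 329--336.

\end{thebibliography}

\end{document}
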